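\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On graphs without cycles of length $\ell$ modulo $k$ for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s asked for the maximum number of edges in an $n$-vertex graph with no cycle of length $\ell$ modulo $k$, when $k\mathbb{Z}+\ell$ contains an even integer. The answer has been known only for $k\le 4$, and for $\ell\in\{0,2\}$ when $k$ is odd. We solve the problem for every sufficiently large $k$ and all but $O(\sqrt k)$ residues $\ell$. In particular, for large odd $k$, the maximum number of edges in an $n$-vertex graph with no cycle of length $1$ modulo $k$ is $q\binom k2+\binom{r+1}2$, where $n-1=(k-1)q+r$ and $0\le r\le k-2$, and we describe all extremal graphs. This confirms a conjecture of Bai, Grzesik, Li and Prorok for large $k$. The order $\sqrt k$ of the exceptional range is best possible for our formula. As a corollary, Verstra\"ete's conjecture on $k$ cycles of consecutive even lengths holds for large $k$.
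\end{abstract}

\section{Introduction}

Graphs in this paper are finite, and they are simple unless we call them multigraphs. Undefined terms follow \cite{Die}.

Let $k>\ell\ge0$ be integers such that $k\mathbb{Z}+\ell$ contains an even integer. Write $ex(n,\mathcal C_{\ell\bmod k})$ for the largest number of edges in an $n$-vertex graph with no cycle of length $\ell$ modulo $k$, and put $c_{\ell,k}=\sup_n ex(n,\mathcal C_{\ell\bmod k})/n$. Bollob\'as \cite{B77} proved that $c_{\ell,k}$ is finite, as Burr and Erd\H{o}s \cite{Erd76} had conjectured, and Erd\H{o}s asked for the exact extremal numbers.

The values $c_{0,3}=2$, $c_{2,3}=3$, $c_{0,4}=\frac{19}{12}$ and $c_{2,4}=\frac52$ were found in \cite{CS94}, \cite{DKOT91,Sai92}, \cite{G+26} and \cite{GLMX24}, respectively. The following theorem completed the list for $k\le4$.

\begin{theorem}[Bai, Li, Pan and Zhang \cite{BLPZ}]\label{thm:three}
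If $n-1=9q+r$ with $0\le r\le8$, then $ex(n,\mathcal C_{1\bmod 3})=15q+\lfloor 3r/2\rfloor$.
\end{theorem}

Bai, Chu, Li, Park and Ryu \cite{BCLPR} went on to find all the extremal graphs and to solve the 2-connected version. For $k\ge5$, only the residues $0$ and $2$ with $k$ odd have been settled: there $c_{0,k}=k-1$ and $c_{2,k}=k$, by the minimum degree theorems of Bai, Grzesik, Li and Prorok \cite{BGLP} and of Gao, Huo, Liu and Ma \cite{GHLM}. For $\ell\ge3$, Sudakov and Verstra\"ete \cite{SV17} determined $c_{\ell,k}$ up to an absolute constant factor. The expected continuation of Theorem \ref{thm:three} is as follows.

\begin{conjecture}[{\cite[Conjecture 1.13]{BGLP}}]\label{conj}
For odd $k\ge5$ and $n\ge k$, we have $ex(n,\mathcal C_{1\bmod k})\le\frac k2(n-1)$. If $k-1$ divides $n-1$, then the extremal graphs are those whose blocks are all copies of $K_k$.
\end{conjecture}

Our main result proves this for large $k$, with an exact formula for every $n$. For an even integer $\lambda\ge4$, write $n-1=(\lambda-2)q+r$ with $0\le r\le\lambda-3$, and set
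\[
f_\lambda(n)=q\binom{\lambda-1}2+\binom{r+1}2 .
\]
Let $\mathcal G_\lambda(n)$ be the family of connected $n$-vertex graphs with $q$ blocks $K_{\lambda-1}$ and, if $r>0$, one further block $K_{r+1}$. These graphs have $f_\lambda(n)$ edges.

\begin{theorem}\label{thm:one}
For every sufficiently large odd $k$ and every $n\ge1$,
\[
ex(n,\mathcal C_{1\bmod k})=q\binom k2+\binom{r+1}2,\quad\text{where } n-1=(k-1)q+r,\ 0\le r\le k-2 .
\]
The extremal graphs are exactly the members of $\mathcal G_{k+1}(n)$.
\end{theorem}

Theorem \ref{thm:one} is the case $\lambda=k+1$ of the next result.

\begin{theorem}\label{thm:all}
There is an absolute constant $C$ with the following property. Let $\lambda$ be the least integer with $\lambda\ge3$ and $\lambda\equiv\ell\bmod k$.
\begin{enumerate}[$(1)$]
\item If $\lambda$ is even and $\lambda\ge C\sqrt k$, then $ex(n,\mathcal C_{\ell\bmod k})=f_\lambda(n)$ for every $n$, and the extremal graphs are exactly the members of $\mathcal G_\lambda(n)$.
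\item If $k\ge C$, both $k$ and $\lambda$ are odd, $\lambda\le k$ and $t=\frac{k+\lambda}2-1$, then $ex(n,\mathcal C_{\ell\bmod k})=t(n-t)$ for every $n\ge2t$, and $K_{t,n-t}$ is the only extremal graph.
\end{enumerate}
\end{theorem}

For large $k$, part (1) also proves Conjecture 1.14 of \cite{BGLP} (even $k$ and $\ell=2$), and part (2) settles the cases addressed by Conjecture 1.15 of \cite{BGLP} (odd $k>\ell\ge3$). Table \ref{tab} lists the resulting constants. The condition $\lambda\ge C\sqrt k$ is best possible up to the value of $C$, because the formula in (1) is false whenever $\lambda\le\sqrt k$ (Proposition \ref{prop:sharp}).

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c|c|c}
\hline\hline
 & $\ell=0$ & $\ell=1$ & $\ell=2$ & odd $\ell\ge3$ & even $\ell\ge C\sqrt k$\\\hline
$k$ odd & $k-1$ (\cite{BGLP}) & $\frac k2$ & $k$ (\cite{BGLP,GHLM}) & $\frac{k+\ell-2}2$ & $\frac{\ell-1}2$\\\hline
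$k$ even & $\frac{k-1}2$ & -- & $\frac{k+1}2$ & -- & $\frac{\ell-1}2$\\\hline\hline
\end{tabular}
\caption{The values of $c_{\ell,k}$ for large $k$. Entries without a reference are new.}\label{tab}
\end{table}

Both theorems come from a statement that involves no modulus. Call a graph \emph{$(d,c)$-poor} if it has no cycle of length $2d$ and does not have $cd^2$ or more cycles of consecutive even lengths.

\begin{theorem}\label{thm:key}
There are $c>0$ and $d_0$ such that the following holds for every $d\ge d_0$ and every $(d,c)$-poor graph $G$ on $n$ vertices.
\begin{enumerate}[$(1)$]
\item $e(G)\le f_{2d}(n)$, with equality if and only if $G\in\mathcal G_{2d}(n)$.
\item If $n\ge2d-2$ and $G$ has no cycle of length $\lambda$ for some odd $\lambda$ with $3\le\lambda\le d$, then $e(G)\le(d-1)(n-d+1)$, with equality if and only if $G\cong K_{d-1,n-d+1}$.
\end{enumerate}
\end{theorem}

Verstra\"ete \cite{V16} conjectured that the next statement holds for every $k$. It was known for $k\le2$ (see \cite{GLMX24}), and Lin \cite{Lin} proved it for $n\le4k+1$.

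\begin{corollary}\label{cor}
Let $k$ be sufficiently large. An $n$-vertex graph without $k$ cycles of consecutive even lengths has at most $\frac{2k+1}2(n-1)$ edges, and for $n\ge2$ equality holds only if every block is $K_{2k+1}$.
\end{corollary}

Several of our tools come from earlier work. Lemma \ref{lem:bfs} combines the breadth-first search argument of Bondy and Simonovits \cite{BS74} and Verstra\"ete \cite{V00} with P\'osa's lemma, as in \cite{SV08,SV17}. Locating small dense pieces in a sparse graph is in the spirit of Pokrovskiy's hyperstability theorem \cite{Pok}, and Lemma \ref{lem:paths} uses the reservoir idea of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. The closest work in method is that of Milojevi\'c, Montgomery, Pokrovskiy and Sudakov \cite{MMPS} on the harmonic sum of cycle lengths. They also study clusters in a minimal counterexample, and cycles that pass through many clusters. Their clusters are built by sublinear expansion, whereas ours are defined by connectivity.

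Section \ref{section:pre} collects notation and tools. Section \ref{section:conn} treats highly connected graphs, and Section \ref{section:proof} proves Theorem \ref{thm:key}. In Section \ref{section:end} we deduce Theorem \ref{thm:all} and Corollary \ref{cor} and state what remains open.

\section{Notations and preliminaries}\label{section:pre}

We write $|G|$, $e(G)$ and $\delta(G)$ for the order, size and minimum degree of $G$. Disjoint means vertex-disjoint, and for real $s$, $s$-connected means $\lceil s\rceil$-connected. The notation $\alpha\ll\beta$ means that $\alpha>0$ is sufficiently small in terms of $\beta$. We shorten $(d,c)$-poor to \emph{poor}. Every subgraph of a poor graph is poor.

A \emph{theta} is a cycle together with a chord. Its \emph{arcs} are the two paths along the cycle between the ends of the chord. Besides Menger's theorem, Szemer\'edi's regularity lemma (see \cite{Die}) and McDiarmid's bounded differences inequality \cite{McD}, we use the following results, in which $G$ has $n$ vertices.

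\begin{enumerate}[(T1)]
\item (Dirac \cite{Dir}) If $G$ is 2-connected, then it has a cycle of length at least $\min\{n,2\delta(G)\}$.
\item (Erd\H{o}s and Gallai \cite{EG}) $G$ has a path of length at least $2e(G)/n$. If $G$ has no cycle longer than $s$, where $s\ge2$, then $e(G)\le s(n-1)/2$.
\item (Kopylov \cite{Kop}) If $G$ is 2-connected, $n\ge2t+2\ge6$ and $G$ has no cycle longer than $2t+1$, then $e(G)\le\max\{\binom{2t}2+2(n-2t),\ tn-\binom{t+1}2+1\}$.
\item (Brandt \cite{Bra}) If $G$ is non-bipartite and $e(G)>(n-1)^2/4+1$, then $G$ has cycles of all lengths from $3$ to its circumference.
\item (Brandt, Faudree and Goddard \cite{BFG}) If $G$ is non-bipartite and $\delta(G)\ge(n+2)/3$, then $G$ has girth $3$ or $4$ and has cycles of all lengths from its girth to its circumference.
\item (Liu and Ma \cite{LM18}) If $G$ is bipartite, then it has $\delta(G)-1$ cycles of consecutive even lengths.
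\item (Mader; see \cite[Theorem 1.4.3]{Die}) If $s$ is a positive integer and $G$ has average degree at least $4s$, then $G$ has an $(s+1)$-connected subgraph $H$ with $e(H)/|H|>e(G)/n-s$.
\item (Thomas and Wollan \cite{TW}) Every $10s$-connected graph is $s$-linked.
\item (\cite{BS74,V00}) Let $(A,B)$ be a partition of the vertices of a theta $\Theta$ into two nonempty sets. Unless $\Theta$ is bipartite with classes $A$ and $B$, it has paths with one end in $A$ and the other in $B$ of all lengths $1,\dots,|\Theta|-1$.
\end{enumerate}

\begin{lemma}\label{lem:theta}
\begin{enumerate}[$(1)$]
\item If $r\ge2$ and $e(G)\ge2r|G|>0$, then $G$ has a theta whose arcs both have length at least $r$.
\item If $G$ is $22(j+1)$-connected and we are given $2j$ disjoint paths of length $1$ or $2$, then $G$ has a theta in which the interior of each arc contains $j$ of these paths.
\item If the edges of a theta have signs in $\mathbb Z_2$, then the theta has a cycle with sign sum $0$. This cycle contains an arc.
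\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a longest path $v_0v_1\ldots$ in a subgraph of minimum degree at least $2r$. Let $v_{i_1},v_{i_2},\ldots$ be the neighbors of $v_0$ in order. Use the cycle $v_0v_1\ldots v_{i_{2r}}v_0$ and the chord $v_0v_{i_r}$.

(2) Choose an edge $xy$, neighbors $x_1,x_2$ of $x$ and neighbors $y_1,y_2$ of $y$, with all six vertices distinct and off the given paths. Delete $x$, $y$ and the internal vertices of the given paths. By (T8) the rest is $(2j+2)$-linked. So for $i=1,2$ we can join $x_i$ to $y_i$ through $j$ of the given paths, using $2j+2$ disjoint linking paths in all.

(3) Every edge lies on exactly two of the three cycles, so the three sign sums cannot all be $1$.
\end{proof}

\begin{lemma}\label{lem:bfs}
Let $H$ have average degree at least $a\ge48$. Then there are an integer $h$ with $1\le h\le12|H|/a$ and an even integer $m$ such that $H$ has cycles of lengths $2h+2,2h+4,\ldots,2h+m-2$, and $H$ has a subgraph with at most $m$ vertices and average degree at least $a/48$.
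\end{lemma}

\begin{proof}
Take a connected bipartite subgraph of minimum degree at least $a/4$. Its diameter is at most $12|H|/a$. Fix a breadth-first search tree in it, with levels $L_0,L_1,\ldots$. Some two consecutive levels $L_i,L_{i+1}$ span a graph of average degree at least $a/8$, which has a subgraph $H'$ with $\delta(H')\ge a/16\ge3$.

Take a longest path $P$ of $H'$ and fix its first vertex. Let $X$ be the set of last vertices of the paths obtained from $P$ by sequences of rotations, and let $X'$ consist of $X$ and its neighbors in $H'$. Then $X'\subseteq V(P)$, and $|X'|\le3|X|$ by P\'osa's lemma \cite{Pos}. Hence $H'[X']$ has average degree at least $a/48$. Let $w$ be the first vertex of $P$ in $X'$. No rotation changes the part of $P$ up to $w$, so $w$ is adjacent to the last vertex $x$ of some rotated path. The edge $xw$ closes a cycle containing $X'$, and this cycle has a chord at $x$. We obtain a theta $\Theta$ whose order $m$ is even and at least $|X'|$.

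Consider the smallest subtree of the search tree containing $V(\Theta)\cap L_i$. Its root lies in some level $L_{i-h}$ with $h\ge1$. Let $A$ be the set of vertices of $V(\Theta)\cap L_i$ in one branch at this root. The set $V(\Theta)\setminus A$ is not independent in $\Theta$. So (T9) gives paths of lengths $2,4,\ldots,m-2$ in $\Theta$ from $A$ to $L_i\setminus A$. Each of them is closed into a cycle by a tree path of length $2h$.
\end{proof}

Given $d$, a \emph{$\gamma$-spot} is a connected bipartite graph $S$ with $\delta(S)>\gamma d$ and the following property, where $\chi:V(S)\to\mathbb Z_2$ is a proper coloring. For all distinct $x,y\in V(S)$, every set $Y$ of at most $\gamma d$ vertices, and every integer $p\equiv\chi(x)+\chi(y)\bmod 2$ with $3\le p\le\gamma d$, there is an $(x,y)$-path of length $p$ in $S$ with no internal vertex in $Y$.

\begin{lemma}\label{lem:spot}
\begin{enumerate}[$(1)$]
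\item Let $1/d\ll\gamma\ll\alpha,\varepsilon$. Every graph with at most $2d$ vertices and average degree at least $\alpha d$ contains a $\gamma$-spot of order at most $\varepsilon d$.
\item Let $1/d\ll c\ll\gamma\ll\varepsilon$. Every poor graph of average degree at least $\varepsilon d$ contains a $\gamma$-spot of order at most $\varepsilon d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\eta=\alpha/100$. The regularity lemma gives an $\eta$-regular pair $(A,B)$ of density at least $\alpha/10$ with $|A|=|B|\le\varepsilon d/2$, where $|A|/d$ is bounded below in terms of $\alpha$ and $\varepsilon$. Deleting at most $\eta|A|$ vertices from each side leaves a bipartite graph $S$ with $\delta(S)\ge\alpha|A|/20$. We may assume that $2\gamma d+2\le\alpha|A|/40$. Given $x,y,Y,p$, greedily build a path of length $p-3$ from $x$ whose other vertices avoid $Y\cup\{y\}$. Its last vertex $x'$ lies in the class opposite to $y$. Each of $x'$ and $y$ has more than $\eta|A|$ unused neighbors outside $Y$. By regularity an edge joins these two sets of neighbors, and it completes the path.

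(2) Lemma \ref{lem:bfs} and poorness give a subgraph with at most $3cd^2$ vertices and average degree at least $\varepsilon d/48$. Apply Lemma \ref{lem:bfs} again to this subgraph. Now $h\le d-1$, as $c\ll\varepsilon$. Since $2d$ is not a cycle length, we get $m<2d$. So there is a subgraph with fewer than $2d$ vertices and average degree at least $\varepsilon d/48^2$, and (1) applies.
\end{proof}

An \emph{ear} of a spot $S$ is a path of length at least $2$ that meets $S$ exactly in its two ends.

\begin{lemma}\label{lem:ears}
Let $1/d\ll\gamma$, and let $S$ be a $\gamma$-spot with proper coloring $\chi$. Suppose that $S$ has $r\le\gamma d/20$ disjoint ears, each of length at most $\sqrt d$, and of total length $\Lambda$. Let $x,y\in V(S)$ be distinct, let $|Y|\le\gamma d/2$, and suppose that the ears avoid $Y\cup\{x,y\}$. Then for every $p\equiv\chi(x)+\chi(y)\bmod2$ with $4\le p\le\Lambda-2\sqrt d$, the union of $S$ and the ears has an $(x,y)$-path of length $p$ with no internal vertex in $Y$. In particular, if $\Lambda\ge2d+2\sqrt d$, then this union has a cycle of length $2d$.
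\end{lemma}

\begin{proof}
The sign of an ear is its length plus the colors of its ends, modulo $2$. Arrange all but at most two ears into pairs of equal sign. For $i\ge0$, join $x$ to $y$ through the ears of the first $i$ pairs by $2i+1$ links in $S$, each of length $3$ or $4$. The links can be chosen one by one, since at most $|Y|+5r+2\le\gamma d$ vertices must be avoided.

The resulting lengths $p_i$ are all congruent to $\chi(x)+\chi(y)$. They satisfy $p_0\le4$ and $p_{i+1}-p_i\le2\sqrt d+9$, and the last one is at least $\Lambda-2\sqrt d$. Take the largest $i$ with $p_i\le p$, and make the last link longer by $p-p_i\le2\sqrt d+9$. For the final assertion, take an edge $xy$ of $S$ off the ears and put $p=2d-1$.
\end{proof}

\section{Cycle lengths in highly connected graphs}\label{section:conn}

We show in turn that a poor graph of connectivity linear in $d$ has bounded diameter, has paths of almost all possible lengths, and cannot have both minimum degree at least $d$ and order at least $2d$.

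\begin{lemma}\label{lem:diam}
Let $1/d\ll c\ll1/\Delta\ll\sigma\le1$, and let $H$ be poor and $\sigma d$-connected. Then $H-Y$ has diameter at most $\Delta$ whenever $|Y|\le\sigma d/2$.
\end{lemma}

\begin{proof}
Put $\varepsilon=\sigma/10$ and take $\gamma\le\varepsilon$ from Lemma \ref{lem:spot}(2). In this proof, a spot is a $\gamma$-spot of order at most $\varepsilon d$. Set
\[
J=\lceil4/\gamma\rceil,\quad R=8J,\quad \beta=\min\Bigl\{\frac\gamma{20},\frac\sigma{10R}\Bigr\},\quad D=\lceil2/\beta\rceil,\quad C_0=\frac{3(2D+5)(RD+1)}\gamma,
\]
and choose $\kappa$ with $c\ll\kappa\ll1/C_0$. Let $m(H)$ be the maximum number of disjoint spots in $H$.

\setcounter{claim}{0}
\begin{claim}\label{cl:link}
Let $1\le j\le\kappa d$, and fix one edge in each of $2j$ disjoint spots. Let $\Theta$ be a theta of minimum order in which the interior of each arc contains $j$ of these edges. Then for some even $a\le|\Theta|$, the graph $H$ has cycles of all even lengths in $[a,a+j\gamma d/2]$.
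\end{claim}

\begin{proof}
Such a theta exists by Lemma \ref{lem:theta}(2). Deleting the fixed edges and the ends of the chord leaves $2j+2$ disjoint paths. Let $S$ be one of the spots. On each path meeting $S$, consider the subpath from its first to its last vertex in $S$. Suppose that some of these subpaths have length more than $4$. Remove the interiors of all such subpaths, and replace them one by one with paths of length $3$ or $4$ in $S$. This is possible because at most $10j+12\le\gamma d$ vertices must be avoided, and it contradicts the minimality of $\Theta$.

Hence $\Theta$ has at most $10j+12$ vertices in each spot. By Lemma \ref{lem:theta}(3), it has an even cycle containing at least $j$ fixed edges. Each of these edges can be replaced independently, inside its spot, by a path of any odd length up to $\gamma d$.
\end{proof}

Taking $j=\lfloor\kappa d\rfloor$ and using poorness, we see that $m(H)\le2\kappa d$.

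\begin{claim}\label{cl:diam}
If $|Y|\le\sigma d/2$, then $H'=H-Y$ has diameter at most $C_0\,m(H)$.
\end{claim}

\begin{proof}
The graph $H'$ is connected and $\delta(H')\ge\sigma d/2$. Take a maximal family of disjoint spots in $H'$, say $m$ of them, so that $1\le m\le m(H)\le 2\kappa d$. Let $W$ be the union of their vertex sets and put $U=V(H')\setminus W$. By Lemma \ref{lem:spot}(2), every subgraph of $H'[U]$ has average degree less than $\varepsilon d$.

A vertex of $U$ is \emph{shallow} if it has at least $\sigma d/4$ neighbors in $W$. It is \emph{tied} to a spot of the family if it has at least three neighbors there. A \emph{spider} is a tree in $H'[U]$ formed by $R$ paths of length $D$ that share only their first vertex and whose last vertices, the \emph{feet}, are shallow. A spider is \emph{wide} if its feet are tied to at least $R$ spots altogether, and \emph{narrow} otherwise.

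We first show that there are fewer than $m$ disjoint wide spiders. Suppose that there are $m$, and join each of them to the spots to which its feet are tied. This auxiliary graph has $2m$ vertices and at least $8Jm$ edges. For each of its edges, select a foot with two neighbors of the same color in the spot, and let that color be the sign of the edge. By Lemma \ref{lem:theta}(1) and (3), some cycle with sign sum $0$ passes through $j$ spots, where $J\le j\le m$.

We lift this cycle to $H'$. Cross each spider between the selected feet, by a path of length $0$ or $2D$. Enter and leave each spot at distinct vertices of the selected colors, and cross it by a path of length $3$ or $4$. The result is an even cycle of length at most $j(2D+6)\le2d$. By lengthening the paths in the spots, we reach every larger even length up to $j(\gamma d-1)\ge2d$. This contradicts poorness.

Next consider a narrow spider. Each foot has at least $(\sigma d/4-2m)/R\ge\sigma d/(5R)$ neighbors in a single spot to which it is tied. There are $R$ feet and fewer than $R$ such spots, so two feet have this many neighbors in the same spot. Assign the spider to that spot. If $\lfloor\beta d\rfloor$ disjoint spiders were assigned to one spot, we could extend them greedily to $\lfloor\beta d\rfloor$ disjoint ears of length $2D+2$. Their total length would exceed $3d$, and Lemma \ref{lem:ears} would give a cycle of length $2d$.

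It follows that a maximal family of disjoint spiders has at most $m+\beta dm\le dm$ members. Its vertex set $M$ therefore satisfies $|M|\le(RD+1)dm$. Let $B_0$ be the set of shallow vertices outside $M$. Inductively, let $B_{i+1}$ be the set of vertices of $U\setminus(M\cup B_0\cup\dots\cup B_i)$ with at least $R$ neighbors in $B_i$. From a vertex of $B_D$ we could greedily grow a spider disjoint from $M$, so $B_D=\emptyset$.

Put $U'=U\setminus(B_0\cup\dots\cup B_{D-1})$. A vertex of $U'\setminus M$ has fewer than $\sigma d/4$ neighbors in $W$ and fewer than $R$ in each of $B_0,\dots,B_{D-1}$. So it has at least $\sigma d/5$ neighbors in $U'$. Thus $\frac{\sigma d}5|U'\setminus M|\le\varepsilon d|U'|$, which gives $|U'|\le2|M|$ and
\[
|W\cup U'|\le3(RD+1)dm .
\]
For any vertex $x$ of $H'$, either all neighbors of $x$ lie in $U'$, or $x$ is within distance $D+1$ of a spot of the family. In both cases the ball of radius $D+2$ around $x$ contains at least $\gamma d$ vertices of $W\cup U'$. Vertices spaced $2D+5$ apart on a shortest path have disjoint such balls, and the claim follows.
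\end{proof}

Suppose finally that $m(H)\ge2J$, and apply Claim \ref{cl:link} with $j=J$. By Claim \ref{cl:diam}, the $2J+2$ linking paths in the proof of Lemma \ref{lem:theta}(2) can be chosen one by one, each of length at most $2C_0\kappa d$, on at most $\sigma d/2$ vertices in all. Hence $|\Theta|\le d$. As $J\gamma d/2\ge2d$, we get a cycle of length $2d$, a contradiction. So $m(H)<2J$, and Claim \ref{cl:diam} bounds the diameter by $2JC_0\le\Delta$.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $1/d\ll c\ll1/K\ll\sigma\le1$, and let $H$ be poor and $\sigma d$-connected.
\begin{enumerate}[$(1)$]
\item No path of $H$, and no union of two disjoint paths of $H$, has $2.1d$ or more vertices.
\item If $H$ has a path on $m$ vertices, then there is a map $\chi:V(H)\to\mathbb Z_2$ with the following property. For all distinct $x,y$, every set $Y$ with $|Y|\le\log d$, and every $p\equiv\chi(x)+\chi(y)\bmod2$ with $K\le p\le m-d/20$, there is an $(x,y)$-path of length $p$ in $H$ with no internal vertex in $Y$.
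\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Delta$ from Lemma \ref{lem:diam}; we may assume that $K\ge2\Delta+4$. Set
\[
\mu=\frac\sigma{5\Delta},\qquad \nu=\frac{\mu}{2\cdot200^{\Delta}},\qquad b=\lceil4\Delta/\nu\rceil .
\]
By Lemma \ref{lem:spot}(2), $H$ contains a $\gamma$-spot $S$ of order at most $d/(1000b)\le\sigma d/4$, where $\gamma$ depends only on $\sigma$. By repeated use of Lemma \ref{lem:diam}, any two nonadjacent vertices are joined by $\lceil\mu d\rceil$ internally disjoint paths of length at most $\Delta$ whose interiors avoid $S$. Fix such paths for every pair.

Consider one path, or two disjoint paths, with $m\le3d$ vertices in total. Cut them into \emph{segments} of $b$ vertices. Discard the fewer than $2b$ leftover vertices and the segments that meet $S$. A \emph{unit} is a remaining segment, or a single vertex lying on none of them. Form a random vertex set $R$ by including each unit independently with probability $1/200$.

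For a nonadjacent pair, the expected number of its fixed paths with interior in $R$ is at least $2\nu d$. This number depends on $O(d)$ units, and each unit changes it by at most $b$. By McDiarmid's inequality, it is less than $\nu d$ with probability $e^{-\Omega(d)}$. The same inequality controls the number of segments in $R$. So we can fix $R$ such that:
\begin{itemize}
\item the segments outside $R$ cover at least $m-0.02d$ vertices;
\item any two nonadjacent vertices that lie in $S$ or on segments have at least $\nu d$ fixed paths with interior in $R$.
\end{itemize}

Divide the segments outside $R$ into $r=O(\sqrt d)$ groups of at most $\sqrt d/(2b+2\Delta)$ segments. Give each group two vertices of $S$, all distinct. Join these two vertices through the segments of the group, using edges or fixed paths with interior in $R$. The joins use at most $\Delta(3d/b+r)<\nu d$ vertices of $R$ in all, so they can be chosen greedily to be internally disjoint. We obtain $r$ disjoint ears of $S$, each of length at most $\sqrt d$, with total length at least $m-0.02d$. If $m\ge2.1d$, then Lemma \ref{lem:ears} gives a cycle of length $2d$. This proves (1).

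For (2), let $\chi$ be a proper coloring on $S$. Let $v\notin V(S)$. By Lemma \ref{lem:diam}, there are $2\lceil\log^2d\rceil$ paths from $v$ to $S$, each of length at most $\Delta$, that pairwise share only $v$ and meet $S$ only in their last vertices. For at least half of them, the length plus the color of the last vertex has the same value modulo $2$. Keep these paths and let $\chi(v)$ be that value. For $v\in V(S)$, keep the trivial path.

Given $x,y,Y,p$, we may assume that $x,y\notin Y$. Choose disjoint kept paths $P_x$ from $x$ and $P_y$ from $y$ that avoid $Y$. Discard the $O(\log d)$ ears that meet $Y'=Y\cup V(P_x)\cup V(P_y)$. The other ears have total length at least $m-0.03d$. Lemma \ref{lem:ears}, applied to $Y'$ and the last vertices of $P_x$ and $P_y$, completes a path of length $p$.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $1/d\ll c\ll\sigma\le1$. A $\sigma d$-connected graph $H$ with $\delta(H)\ge d$ and $|H|\ge2d$ is not poor.
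\end{lemma}

\begin{proof}
Suppose that $H$ is poor, and let $Z$ be a longest cycle. By (T1) and Lemma \ref{lem:paths}(1), its length is $2d+j$ with $1\le j<0.1d$. If $H$ is bipartite, then (T6) gives $d-1$ consecutive even cycle lengths in $[4,2.1d]$, and these must include $2d$. If $H$ is non-bipartite and $|H|\le3d-2$, then (T5) gives a cycle of length $2d$. So $|H|\ge3d-1$.

We claim that $H-V(Z)$ has no edges. Otherwise, let $u\ne v$ be the ends of a longest path in $H-V(Z)$. This path has fewer than $0.1d$ vertices by Lemma \ref{lem:paths}(1). Hence each of $u,v$ has more than $0.9d$ neighbors on $Z$. Say that $a$ of these are common neighbors. The vertices adjacent to $u$ or $v$ cut $Z$ into at least $\max\{0.9d,\,1.8d-a\}$ subpaths. Since $Z$ is longest, each subpath has length at least $2$, and each one starting at a common neighbor has length at least $3$. So $|Z|\ge\max\{1.8d+a,\,3.6d-a\}\ge2.7d$, a contradiction.

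There are thus more than $j$ vertices outside $Z$, each with at least $d$ neighbors on $Z$. The neighbors of such a vertex $v$ cut $Z$ into \emph{gaps} of length at least $2$. At most $j$ gaps are longer than $2$, and none is longer than $j+2$. Call the union of two consecutive gaps of length $2$ a \emph{window} of $v$. Then $v$ has at least $d-2j$ windows, and each edge lies in at most two of them. Replacing a window by the path of length $2$ through $v$ shortens $Z$ by $2$.

If $j$ is odd, take one outside vertex and one of its gaps of odd length $s$, so that $3\le s\le j+2$. Replacing this gap shortens $Z$ by $s-2$. If $j$ is even, skip this step. In both cases, remove the remaining even excess by replacing windows of distinct further vertices, with all replaced subpaths edge-disjoint. These subpaths have at most $2j+1$ edges in total, and $4j+2<d-2j$, so the windows can be chosen greedily. The resulting cycle has length $2d$, a contradiction.
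\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{section:proof}

Fix $\sigma=10^{-4}$, take $K$ from Lemma \ref{lem:paths}, and let $1/d\ll c\ll1/K$. Put $t=d-1$. A \emph{separation} of a graph is a pair of subgraphs whose union is the graph, which have fewer than $\sigma d$ common vertices, and each of which has a vertex outside the other. By Lemma \ref{lem:conn}, a poor graph with minimum degree at least $d$ and order at least $2d$ has a separation. Both of its sides have more than $d$ vertices. We prove each part of the theorem by induction on $n$, beginning with the shorter one.

\subsection*{Part (2)}

Suppose that $e(G)\ge t(n-t)$. We show that $G\cong K_{t,n-t}$. If $n\in\{2t,2t+1\}$, then $e(G)\ge\lfloor n^2/4\rfloor$, and $G$ has a cycle of length at least $d$ by (T2). As $G$ has no cycle of length $\lambda$, (T4) shows that $G$ is bipartite, so $G\cong K_{t,n-t}$. Now let $n\ge2d$.

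Suppose that some vertex $v$ has degree at most $t$. By induction, $G-v\cong K_{t,n-1-t}$ and $v$ has degree exactly $t$. If $v$ has neighbors in both classes, then $G$ has a cycle of length $\lambda$. If it has two neighbors in the larger class, then $G$ has a cycle of length $2d$. Hence $G\cong K_{t,n-t}$.

So we may assume that $\delta(G)\ge d$. Take a separation $(G_1,G_2)$, and put $n_i=|G_i|$ and $\varphi_i=e(G_i)-t(n_i-t)$. Then
\[
0\le e(G)-t(n-t)\le\varphi_1+\varphi_2+\sigma dt-t^2,
\]
so $\varphi_1+\varphi_2\ge0.99t^2$. If $n_i\ge2t$, then $\varphi_i\le0$ by induction. If $n_i<2t$, then either $e(G_i)\le n_i^2/4$, or $G_i$ has no cycle longer than $t$ by (T4). In both cases $e(G_i)\le tn_i/2$, using (T2), and so $\varphi_i\le t(2t-n_i)/2<t^2/2$.

It follows that $n_1,n_2<2t$ and $n_1+n_2\le2.02t$. In particular $n_1\le1.02t$, so any two adjacent vertices of $G_1-V(G_2)$ have a common neighbor. Thus $G$ has a triangle. By (T5), it has cycles of all lengths from $3$ to $d+1$. One of these lengths is $\lambda$, a contradiction.\qed

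\subsection*{Part (1)}

Write $f=f_{2d}$, and let $n-1=2tq+r$ with $0\le r<2t$. Direct calculation gives
\begin{equation}\label{eq:f}
f(n)=tn-\binom{t+1}2+tq+\frac{(t-r)(t-r-1)}2
\end{equation}
and
\begin{equation}\label{eq:super}
f(n_1)+f(n_2)\le f(n_1+n_2-1).
\end{equation}
Indeed, if $r_i$ is the remainder of $n_i-1$ modulo $2t$, then the two sides of \eqref{eq:super} differ by $r_1r_2$ when $r_1+r_2\le2t$, and by $(2t-r_1)(2t-r_2)$ otherwise. So equality holds only when $r_1r_2=0$.

The statement is trivial for $n\le2t+1$. If $G$ is not 2-connected, it follows from induction and \eqref{eq:super}. We therefore assume that $G$ is 2-connected, $n\ge2t+2$ and $e(G)\ge f(n)$, and we seek a contradiction.

\setcounter{claim}{0}
\begin{claim}\label{cl:n}
$n\ge3t+2$.
\end{claim}

\begin{proof}
If $n\le3t+1$, then $e(G)>n^2/4$ by \eqref{eq:f}. By (T4), $G$ has no cycle longer than $2t+1$. Since $q=1$, both terms in (T3) are smaller than $f(n)$, a contradiction.
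\end{proof}

\begin{claim}\label{cl:F}
$G$ has disjoint subgraphs $F$ and $F'$ such that $F$ is $\sigma d$-connected and Hamiltonian, $1.6d\le|F|<2d$, $e(F)\ge|F|^2/4+t^2/2$, and $\delta(F')\ge(1-\sigma)d$.
\end{claim}

\begin{proof}
Put $\psi(H)=e(H)-t|H|+\binom{t+1}2$. Deleting a vertex of degree at most $t$ does not decrease $\psi$. Moreover, every separation $(H_1,H_2)$ of a graph $H$ satisfies
\begin{equation}\label{eq:psi}
\psi(H)\le\psi(H_1)+\psi(H_2)-0.49t^2 .
\end{equation}
By \eqref{eq:f} and Claim \ref{cl:n}, we have $\psi(G)\ge t+1$. By induction, every subgraph on $3t+1$ vertices has $\psi\le t$. So repeatedly deleting vertices of degree at most $t$ ends in a graph $G'$ with $|G'|\ge3t+2$, $\delta(G')\ge d$ and $\psi(G')>0$. Take a separation $(G_1,G_2)$ of $G'$. By \eqref{eq:psi}, we may assume that $\psi(G_1)>0.24t^2$. Let $F'=G_2-V(G_1)$.

Let $F$ be a subgraph of $G_1$ of minimum order subject to $|F|>t$ and $\psi(F)>0.24t^2$. A graph on $t+x$ vertices has $\psi\le\binom x2$, so $|F|\ge1.6d$. By minimality, $\delta(F)\ge d$. By minimality and \eqref{eq:psi}, $F$ has no separation, so it is $\sigma d$-connected. Lemma \ref{lem:conn} gives $|F|<2d$, and $F$ is Hamiltonian by (T1). Finally, $e(F)>t|F|-0.27t^2\ge|F|^2/4+t^2/2$.
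\end{proof}

A \emph{cluster} is a set $X\subseteq V(G)$ such that $G[X]$ is $\sigma d$-connected and has a path on at least $1.4d$ vertices. For example, $V(F)$ is a cluster. Consider families $\mathcal X$ of clusters with two properties: some member $X_0$ contains $V(F)$, and the bipartite incidence graph $T$ between $V(G)$ and $\mathcal X$ is a forest. Choose such a family so that the number $N$ of components of $T$ is minimum.

The components of $T$ partition $V(G)$ into $N$ \emph{regions}, some of which may be single vertices. The minimality of $N$ has two consequences.
\begin{enumerate}[(M1)]
\item If $X\in\mathcal X$, then a vertex outside the region of $X$ has fewer than $\sigma d$ neighbors in $X$. Otherwise we could add it to $X$.
\item No cluster has all its vertices in distinct regions. Otherwise we could add it to $\mathcal X$.
\end{enumerate}

Lemma \ref{lem:paths}(2) gives a map to $\mathbb Z_2$ on each $X\in\mathcal X$. Since $T$ is a forest, we can add constants to these maps so that they are all restrictions of one map $\chi:V(G)\to\mathbb Z_2$. Then distinct $x,y\in X$ are joined in $G[X]$ by paths of all lengths $p\equiv\chi(x)+\chi(y)\bmod2$ with $K\le p\le1.35d$.

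In $X_0$ we have both parities:
\begin{equation}\label{eq:both}
\text{distinct $x,y\in X_0$ are joined in $G[X_0]$ by paths of all lengths in $[2K+2,\,1.35d]$.}
\end{equation}
Indeed, $F$ has at least $t^2/2$ edges $uu'$ with $\chi(u)=\chi(u')$, so one of them avoids $x$ and $y$. To obtain the other parity, take an $(x,u)$-path of length $K$ or $K+1$ avoiding $u'$ and $y$. Follow it by the edge $uu'$, and then by a $(u',y)$-path of the required length avoiding the first path. Both paths exist by Lemma \ref{lem:paths}(2).

The \emph{sign} of an edge $uv$ of $G$ is $\chi(u)+\chi(v)+1$. A \emph{ring} of \emph{size} $s\ge1$ consists of distinct regions $B_1,\dots,B_s$ and vertices $x_i,y_i\in B_i$ such that $y_1x_2,\dots,y_sx_1$ are distinct edges of $G$. It \emph{crosses} the members of $\mathcal X$ lying on the $(x_i,y_i)$-paths of $T$, and its \emph{weight} is the number of these members. A ring is \emph{even} if its $s$ edges have sign sum $0$, or if it crosses $X_0$.

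\begin{claim}\label{cl:ring}
If an even ring has size $s$ and weight $j$, then $j<3cd$. If moreover $s\le1.5d$, then $j\le1$.
\end{claim}

\begin{proof}
Suppose that $j\ge2$. The crossed clusters meet only in the vertices on the paths of $T$, so we can choose the paths inside them independently. This gives cycles of all even lengths in $[s+(2K+3)j,\ s+1.3dj]$. If $j\ge3cd$, there are at least $cd^2$ such lengths. If $j<3cd$ and $s\le1.5d$, one of them is $2d$.
\end{proof}

\begin{claim}\label{cl:N}
$N<1.5d$.
\end{claim}

\begin{proof}
Suppose that $N\ge1.5d$. Let $\Gamma$ be the multigraph obtained from $G$ by identifying each region to a vertex and deleting loops. By induction and \eqref{eq:super},
\[
e(\Gamma)\ge f(n)-\sum_{B}f(|B|)\ge f(N)\ge0.74dN,
\]
where the sum is over all regions. For the last inequality, use $f(N)=\binom N2$ if $N\le2t+1$, and \eqref{eq:f} otherwise.

We first bound the multiplicities in $\Gamma$. Two edges of the same sign between two given regions form an even ring of size $2$. By Claim \ref{cl:ring}, they share an end, and their other ends lie in a common member of $\mathcal X$. So all the edges of one sign between the two regions form a star. If this star has at least two leaves, then all its leaves lie in one member of $\mathcal X$, because $T$ is a forest. By (M1), every multiplicity is less than $2\sigma d$.

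Next, fewer than $10N$ pairs of regions are joined by multiple edges. Otherwise, by Lemma \ref{lem:theta}(1), such pairs form a theta whose arcs have length at least $5$. Choose an edge of $G$ for each pair in this theta. On each arc $B_0B_1\ldots B_h$, and for each odd $i\le h-2$, choose the edge between $B_i$ and $B_{i+1}$ again, so that at least one of these two regions is entered and left at different vertices. This is possible because two edges are available. It makes the arc contribute at least $\lfloor(h-1)/2\rfloor\ge\max\{2,h/3\}$ to the weight of any ring containing it. Lemma \ref{lem:theta}(3) now gives an even ring of weight $j\ge2$ and size at most $3j+1$, contrary to Claim \ref{cl:ring}.

The simple graph underlying $\Gamma$ therefore has at least $(0.74-20\sigma)dN\ge0.73dN$ edges. By (T7), it has a $(d/100)$-connected subgraph $\Gamma_1$ with $e(\Gamma_1)\ge0.72d|\Gamma_1|$. Represent each edge of $\Gamma_1$ by one edge of $G$. Call a path of length $2$ in $\Gamma_1$ \emph{active} if its two edges have different ends in the middle region.

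Put $j=\lceil3cd\rceil$. If there were $2j$ disjoint active paths, then Lemma \ref{lem:theta}(2) and (3) would give an even ring of weight at least $j$, contrary to Claim \ref{cl:ring}. So deleting fewer than $6j$ vertices from $\Gamma_1$ leaves a graph $\Gamma_2$ with no active path. This graph is $\sigma d$-connected and has at least $0.71d|\Gamma_2|$ edges. By (T2), it has a path on at least $1.4d$ vertices. As no path is active, all edges of $\Gamma_2$ at a given region have the same end in that region. These ends form a cluster, contrary to (M2).
\end{proof}

\begin{claim}\label{cl:single}
$\mathcal X=\{X_0\}$.
\end{claim}

\begin{proof}
Suppose not. By Claims \ref{cl:ring} and \ref{cl:N}, it suffices to find a ring that crosses $X_0$ and another member of $\mathcal X$. To \emph{shortcut} a path of $G$, whenever it enters a region other than those of its ends, we jump to its last vertex in that region. The remaining edges then pass through distinct regions. Let $B$ be the region of $X_0$.

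Suppose first that $X_0$ shares a vertex $w$ with another member of $\mathcal X$. Let $A$ be the set of vertices of $G$ in the component of $T-w$ containing $X_0$, and put $A'=B\setminus(A\cup\{w\})$. Since $G-w$ is connected, it has a path from $A$ to $A'$ with no internal vertex in $B$. Shortcutting this path gives a ring whose path of $T$ in $B$ passes through $w$. This ring crosses $X_0$ and another member.

Otherwise $B=X_0$, and some other region $B'$ has at least two vertices. As $G$ is 2-connected, there are two disjoint paths from $B$ to $B'$. Choose $B'$ and the two paths so that their total length is minimum. Then no third region meets both paths. Shortcutting them gives a ring that crosses $X_0$ and a member of $\mathcal X$ inside $B'$.
\end{proof}

By Claims \ref{cl:N} and \ref{cl:single}, fewer than $1.5d$ vertices lie outside $X_0$. The disjoint graphs $F$ and $F'$ have paths on at least $1.6d$ and $0.99d$ vertices, respectively. So Lemma \ref{lem:paths}(1) shows that $V(F')\not\subseteq X_0$. By (M1), the nonempty graph $F''=F'-X_0$ has minimum degree at least $(1-2\sigma)d$. Since $|F''|<1.5d$, any two of its vertices have at least $0.4d$ common neighbors. Thus $F''$ is $\sigma d$-connected and has a path on at least $0.99d$ vertices. By Lemma \ref{lem:paths}(2), any two of its vertices are joined in $F''$ by paths of all lengths of one parity in $[K,0.94d]$.

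Take two disjoint paths from $X_0$ to $F''$. Their internal vertices lie outside $X_0\cup V(F'')$, so their total length is at most $0.51d+2$. Together with \eqref{eq:both}, they give cycles of all lengths in $[0.6d,2.2d]$. One of these lengths is $2d$, and this contradiction completes the proof.\qed

\section{Extremal graphs and concluding remarks}\label{section:end}

\begin{proof}[\bf Proof of Theorems \ref{thm:one} and \ref{thm:all}]
In part (1) of Theorem \ref{thm:all}, put $d=\lambda/2$. In part (2), put $d=(k+\lambda)/2$, and note that $\lambda\le d$. In both cases $2d\equiv\ell\bmod k$. Any $k$ consecutive even integers include one congruent to $2d$ modulo $k$. If $C$ is large enough, then $d\ge d_0$ and $cd^2\ge k$. Hence every graph with no cycle of length $\ell$ modulo $k$ is $(d,c)$-poor, and it has no cycle of length $\lambda$. Theorem \ref{thm:key} gives the upper bounds and the equality cases.

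Conversely, the members of $\mathcal G_\lambda(n)$ have only cycles shorter than $\lambda$, and $K_{t,n-t}$ has only even cycles shorter than $k+\lambda$. So the bounds are attained. Theorem \ref{thm:one} follows because $k+1\ge C\sqrt k$ for large $k$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Suppose that $n\ge2$, that $e(G)\ge\frac{2k+1}2(n-1)$, and that $G$ does not have $k$ cycles of consecutive even lengths. Then some $2d\in\{4,6,\dots,2k+2\}$ is not a cycle length. By Lemma \ref{lem:bfs}, $G$ has a subgraph with at most $2k$ vertices and average degree at least $k/48$. Apply Lemma \ref{lem:spot}(1) with $k$ in the role of $d$. The resulting spot has cycles of all even lengths in $[4,\gamma k]$, for an absolute constant $\gamma>0$.

Hence $d>\gamma k/2$, and $G$ is $(d,c)$-poor when $k$ is large. Theorem \ref{thm:key}(1) gives $e(G)\le f_{2d}(n)\le\frac{2d-1}2(n-1)$. So $d=k+1$, equality holds throughout, and every block of $G$ is $K_{2k+1}$.
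\end{proof}

The next construction shows that Theorem \ref{thm:all}(1) needs a lower bound on $\lambda$ of order $\sqrt k$.

\begin{proposition}\label{prop:sharp}
If $\ell$ is even and $4\le\ell\le\sqrt k$, then $c_{\ell,k}>\frac{\ell-1}2$.
\end{proposition}

\begin{proof}
Arrange $\ell+1$ copies of $K_{\ell-1}$ cyclically, so that consecutive copies share one vertex, these shared vertices are distinct, and there are no other intersections. The resulting graph has $m=(\ell+1)(\ell-2)<k$ vertices and $\frac{\ell-1}2m$ edges. A cycle either lies in one copy or uses an edge of every copy, so its length is not $\ell$. It is also too short to have any other length congruent to $\ell$ modulo $k$. Connected graphs whose blocks are all copies of this graph show that $c_{\ell,k}\ge\frac{\ell-1}2\cdot\frac m{m-1}$.
\end{proof}

Two parts of Erd\H{o}s's problem remain open. First, our proof needs $k$ to be large, and the regularity lemma makes the threshold enormous. Conjecture \ref{conj} is therefore still unproved for small $k$, starting with $k=5$. Some lower bound on $k$ is necessary: for $k=3$, the formula of Theorem \ref{thm:one} gives $\lfloor\frac32(n-1)\rfloor$, which the Petersen graph exceeds. Second, we do not determine $c_{\ell,k}$ for even $\ell$ with $4\le\ell<C\sqrt k$. For fixed even $\ell$ and growing $k$, it was shown in \cite{SV17} that $c_{\ell,k}$ has the same order as $ex(k,C_\ell)/k$. So this range contains the Tur\'an problem for even cycles.

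\end{document}
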